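# The Borel conjecture at inaccessible cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Borel conjecture at an uncountable cardinal $\kappa$ says that every strong measure zero subset of ${}^\kappa2$ has size at most $\kappa$. Halko and Shelah refuted it for successor cardinals $\kappa=\kappa^{<\kappa}$, and the inaccessible case has remained open. We prove, from large cardinals, that it is consistent at an inaccessible $\kappa$. The cardinal can be measurable or supercompact, or it can be weakly inaccessible and equal to the continuum. Using the trees of collapsed hulls of Hayut and Müller, we also show that the conjecture at a weakly compact cardinal requires inner models with measurable cardinals of high Mitchell order.

## 1. Introduction

Let $\kappa=\kappa^{<\kappa}$ be uncountable. For $s\in{}^{<\kappa}2$ let $[s]=\{x\in{}^\kappa2:s\subseteq x\}$. These sets generate the topology of ${}^\kappa 2$. Following Halko [H], a set $X\subseteq{}^\kappa2$ has *strong measure zero* if for every $f:\kappa\to\kappa$ there are $s_\alpha\in{}^{f(\alpha)}2$ with $X\subseteq\bigcup_{\alpha<\kappa}[s_\alpha]$. Every set of size at most $\kappa$ has strong measure zero. The *Borel conjecture* $\mathrm{BC}(\kappa)$ says that no other set does.

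### Previous results

Laver [L1] proved the consistency of the classical conjecture $\mathrm{BC}(\omega)$. Halko and Shelah [HS] proved that $\mathrm{BC}(\kappa)$ is false for every successor cardinal $\kappa=\kappa^{<\kappa}$. Whether it can hold at an inaccessible cardinal is an open problem from the list [KLLS]; see also the introduction of [CS].

The best result in the positive direction is due to Chapman and Schürz [CS]. They obtained a model in which $\kappa$ is inaccessible, $2^\kappa=\kappa^{++}$, and the strong measure zero sets are exactly the sets of size at most $\kappa^+$. A direct adaptation of Laver's proof is blocked by the theorem of Khomskii, Koelbing, Laguzzi and Wohofsky [KKLW] that generalized Laver forcings add $\kappa$-Cohen reals.

### New results

Write $\mathfrak b_\kappa$ and $\mathfrak d_\kappa$ for the bounding and dominating numbers of ${}^\kappa\kappa$. Write $\mathcal M_\kappa$ for the ideal of unions of $\kappa$ many nowhere dense subsets of ${}^\kappa2$.

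**Theorem A.** *Let $\kappa$ be $(\kappa+2)$-strong.*

1. *Suppose $\lambda$ is regular and $\kappa^{++}\le\lambda\le2^\kappa$. There is a generic extension, with the same cardinals and the same value of $2^\kappa$, in which $\kappa$ is inaccessible, $\mathrm{BC}(\kappa)$ holds, and*
$$\operatorname{cov}(\mathcal M_\kappa)=\kappa^+,\qquad \mathfrak b_\kappa=\mathfrak d_\kappa=\lambda,\qquad \operatorname{non}(\mathcal M_\kappa)=2^\kappa .$$
2. *Suppose $2^\kappa=2^{\kappa^+}$. There is a cardinal-preserving generic extension in which $\kappa$ is measurable and $\mathrm{BC}(\kappa)$ holds. If $\kappa$ is supercompact, it can be kept supercompact.*
3. *In these models $\mathrm{BC}(\kappa)$ remains true after adding $\kappa$ Cohen reals. Thus $\mathrm{BC}(\kappa)$ is also consistent with $\kappa=\kappa^{<\kappa}=2^{\aleph_0}$.*

All the hypotheses are consistent relative to a supercompact cardinal: make $\kappa$ indestructible [L2] and force with $\operatorname{Add}(\kappa,\theta)$, where $\theta=\theta^{\kappa^+}$ is as large as desired.

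Part (1) gives in particular
$$\operatorname{cov}(\mathcal M_\kappa)<\mathfrak b_\kappa=\mathfrak d_\kappa<\operatorname{non}(\mathcal M_\kappa)$$
in the higher Cichoń diagram of [BBFM]. An unpublished model of Shelah for the first inequality is reported in [KKLW]. I know of no earlier model for the last inequality at an inaccessible cardinal.

**Theorem B.** *Assume there is no inner model with a Woodin cardinal, and let $K$ be the core model. Suppose that $\kappa$ is weakly compact and that every closed strong measure zero subset of ${}^\kappa2$ has size at most $\kappa$. Then club many $\gamma<\kappa$ are inaccessible in $K$, and for every $\mu<\kappa$ the set $\{\gamma<\kappa:o^K(\gamma)\ge\mu\}$ is stationary.*

### Method

Hayut and Müller [HM], building on an argument of Solovay, study a tree whose nodes are collapsed Skolem hulls of levels of a canonical inner model. Covering gives the tree $\kappa^+$ branches. The tree is *sealed* because the local witnesses along any branch have a limit that belongs to the inner model.

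In Section 2 we show that this tree is a counterexample to $\mathrm{BC}(\kappa)$ unless there is a club of $K$-regular cardinals. This proves Theorem B.

For Theorem A we use Radin forcing, which adds a club of former regular cardinals. A cover in the Radin extension has local witnesses, and they have a limit in the ground model. That limit can account for only $\kappa$ many points of a given set of size $\kappa^+$. The last counting step comes from Woodin's proof that diamond can fail at an inaccessible cardinal (see [BN]). To apply it to sets that are not in the ground model, we use Ben-Neria's description of the clubs in a Radin extension.

## 2. Trees of hulls: proof of Theorem B

**Lemma 1.** *Let $Z\subseteq{}^\kappa2$. Suppose that $Z{\restriction}\gamma=\{z{\restriction}\gamma:z\in Z\}$ has size at most $|\gamma|$ for stationarily many $\gamma<\kappa$. Then the closure of $Z$ has strong measure zero.*

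*Proof.* We may assume $Z\neq\emptyset$. Given $f$, choose such a $\gamma>0$ closed under $f$. List $Z{\restriction}\gamma$ as $\langle t_\alpha:\alpha<\gamma\rangle$. The sets $[t_\alpha{\restriction}f(\alpha)]$ for $\alpha<\gamma$ already cover the closure of $Z$. ∎

Assume there is no inner model with a Woodin cardinal, and let $K$ be the core model of [JS]. We use three known results.

- **Condensation** [St, Theorem 5.1]. Let $N$ be a level of $K$. Let $\pi:H\to N$ be fully elementary, with $H$ transitive and $\operatorname{crit}(\pi)=\rho_\omega(H)$ a cardinal of $V$. Then $H$ is a level of $K$. (The other alternative in the cited theorem requires an extender indexed at $\operatorname{crit}(\pi)$, and no extender is indexed at a cardinal.)
- **Weak covering** [SS, Theorem 3.1]. If $\kappa$ is weakly compact, then $(\kappa^+)^K=\kappa^+$.
- **Covering at limit cardinals** [MS]. If $\gamma>\omega_2$ is regular in $K$ and $\omega<\operatorname{cf}(\gamma)<|\gamma|$, then $o^K(\gamma)\ge\operatorname{cf}(\gamma)$.

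Let $\kappa$ be as in Theorem B. For each $x\in{}^\kappa2\cap K$ choose a level $N_x$ of $K$ with $x\in N_x$ and $\rho_\omega(N_x)=\kappa$. Let $Y_x(\gamma)$ be the full Skolem hull of $\gamma\cup\{x\}$ in $N_x$. The set
$$C_x=\{\gamma<\kappa:\gamma\text{ is an uncountable cardinal and }Y_x(\gamma)\cap\kappa=\gamma\}$$
is a club.

For $\gamma\in C_x$ let $\pi:H\to Y_x(\gamma)$ be the inverse of the transitive collapse. Then $\operatorname{crit}(\pi)=\gamma$, $\pi(\gamma)=\kappa$ and $\pi(x{\restriction}\gamma)=x$. By elementarity, $\rho_\omega(H)=\gamma$ and $\gamma$ is regular in $H$. By condensation, $H$ is a level of $K$. Put
$$n_x(\gamma)=(H,x{\restriction}\gamma),\qquad b_x=\{n_x(\gamma):\gamma\in C_x\}\subseteq V_\kappa .$$
The $b_x$ are branches through the tree of collapsed hulls, as in [HM, Section 3]. Clearly $b_x$ determines $x$.

Each node determines the nodes below it. Indeed, for $\delta<\gamma$ the map $\pi$ carries the hull of $\delta\cup\{x{\restriction}\gamma\}$ in $H$ isomorphically onto $Y_x(\delta)$. So $C_x\cap\gamma$ and $\langle n_x(\delta):\delta\in C_x\cap\gamma\rangle$ can be computed from $n_x(\gamma)$.

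Fix a bijection $e:\kappa\to V_\kappa$. Let $E$ be the club of uncountable limit cardinals $\gamma<\kappa$ with $e[\gamma]=V_\gamma$. Let $z_x$ be the characteristic function of $e^{-1}[b_x]$, and let $Z=\{z_x:x\in{}^\kappa2\cap K\}$. By weak covering, $|Z|=\kappa^+$.

**Claim.** *If $\gamma\in E$ is singular in $K$, then $|Z{\restriction}\gamma|\le\gamma$.*

*Proof.* The restriction $z_x{\restriction}\gamma$ is determined by
$$b_x\cap V_\gamma=\{n_x(\delta):\delta\in C_x\cap\gamma\}.$$
If $\gamma\notin C_x$, this set is empty or is determined by its last node. That node lies in $V_\gamma$, so there are at most $\gamma$ possibilities.

If $\gamma\in C_x$, the set is determined by $n_x(\gamma)=(H,x{\restriction}\gamma)$. Fix a level $Q$ of $K$, of size $\gamma$, that contains a function witnessing that $\gamma$ is singular. Since $H$ is a level of $K$ in which $\gamma$ is regular, it is a proper initial segment of $Q$. Also $x{\restriction}\gamma\in H$. Again there are at most $\gamma$ possibilities. ∎

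If stationarily many $\gamma<\kappa$ were singular in $K$, Lemma 1 would give a closed strong measure zero set of size at least $\kappa^+$. Hence there is a club $C\subseteq E$ of cardinals that are regular, and therefore inaccessible, in $K$.

Let $\mu<\kappa$ be regular and uncountable. The set of $\gamma\in C$ with $\operatorname{cf}(\gamma)=\mu<\gamma$ is stationary. By covering at limit cardinals, each such $\gamma$ has $o^K(\gamma)\ge\mu$. This proves Theorem B. ∎

## 3. Background on Radin forcing

We use ordinary Radin forcing [R], as presented in [G, Section 5] and [BZ, Section 2]. Stronger conditions are smaller.

### Measure sequences

A measure sequence $w$ consists of a cardinal $\kappa_w$ followed by a sequence $\langle w(\xi):\xi<\operatorname{lh}w\rangle$ of $\kappa_w$-complete ultrafilters on $V_{\kappa_w}$. The restriction $w{\restriction}\tau$ keeps $\kappa_w$ and the first $\tau$ measures.

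Let $j:V\to M$ have critical point $\kappa$, with $V_{\kappa+2}\subseteq M$ and ${}^\kappa M\subseteq M$. Such a $j$ exists when $\kappa$ is $(\kappa+2)$-strong. Note that $H((2^\kappa)^+)\subseteq M$. The sequence $u^j$ on $\kappa$ has measures $U_\tau$ defined recursively by
$$A\in U_\tau\iff u^j{\restriction}\tau\in j(A)\qquad(A\subseteq V_\kappa).$$

Let $\mathrm{MS}$ be the usual class of good measure sequences. Its members are derived from embeddings, and their measures concentrate on $\mathrm{MS}$. By a lemma of Cummings and Woodin (see [G, Section 5]), $u^j{\restriction}\tau$ is defined and belongs to $\mathrm{MS}$ for every $\tau<(2^\kappa)^+$. The letters $v,w$ range over $\mathrm{MS}$.

An ordinal $\tau$ is a *repeat point* if $U_\tau\subseteq\bigcup_{\sigma<\tau}U_\sigma$. This is often called a weak repeat point.

If $\operatorname{lh}w>0$, let $F(w)=\bigcap_{\xi<\operatorname{lh} w} w(\xi)$. This filter is $\kappa_w$-complete. It is also closed under diagonal intersections: if $A_y\in F(w)$ for all $y\in V_{\kappa_w}$, then
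$$\{v:v\in A_y\text{ for all }y\in V_{\kappa_v}\}\in F(w).$$

### The forcing

A condition in $\mathbb R_w$ is a finite sequence $\langle(w_0,A_0),\dots,(w_n,A_n)\rangle$ with $w_n=w$. Here $A_i\in F(w_i)$ is a set of measure sequences, or $A_i=\emptyset$ if $\operatorname{lh}w_i=0$. For $i<n$, the pair $(w_i,A_i)$ lies in $V_{\kappa_v}$ for every $v\in A_{i+1}\cup\{w_{i+1}\}$.

A condition is extended by shrinking the sets $A_i$, and by inserting before $(w_i,A_i)$ pairs $(v,B)$ with $v\in A_i$ and $B\subseteq A_i$. An extension that inserts nothing is *direct*.

We write conditions as $t^\frown(w,A)$ and call $t\in V_{\kappa_w}$ the *stem*. In this notation we tacitly discard from $A$ those $v$ with $t\notin V_{\kappa_v}$. The weakest condition is $1_w$.

Let $u=u^j{\restriction}\rho$, where $0<\rho<(2^\kappa)^+$, and let $G\subseteq\mathbb R_u$ be generic. Let $\mathrm{MS}_G$ be the set of $w\ne u$ that appear in conditions in $G$. "Almost all $w$" means all $w$ with $\kappa_w$ sufficiently large below $\kappa$. We use the following standard facts [G, Section 5].

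**(R1)** Conditions with the same stem are compatible, so $\mathbb R_u$ is $\kappa^+$-c.c. It preserves all cardinals. Since $|\mathbb R_u|\le 2^\kappa$, it also preserves the value of $2^\kappa$. If $\operatorname{cf}(\rho)>\kappa$, then $\kappa$ remains inaccessible.

**(R2)** (Prikry property.) Given a condition and a sentence of the forcing language, some direct extension of the condition decides the sentence.

**(R3)** (Factorization.) If $w\in V_\kappa$ has positive length, then $\mathbb R_u$ below $1_w{}^\frown(u,A)$ is the product of $\mathbb R_w$ and the part above $w$. If $w\in \mathrm{MS}_G$, then $G$ induces an $\mathbb R_w$-generic filter $G_w$.

**(R4)** If $A\in F(u)$, then almost all $w\in\mathrm{MS}_G$ lie in $A$. If $A\in U_\tau$ for some $\tau<\rho$, then $\{\kappa_w:w\in A\cap\mathrm{MS}_G\}$ is unbounded in $\kappa$.

We also use a theorem of Ben-Neria [BN], in the form stated in [BZ, Section 2.2].

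**(R5)** Suppose $\operatorname{cf}(\rho)>\kappa$ and $t^\frown(u,A)$ forces that $\dot C$ is a club in $\kappa$. Then there are $A'\subseteq A$ in $F(u)$, and a set $\Gamma$ belonging to $U_\tau$ for all sufficiently large $\tau<\rho$, such that
$$t^\frown(u,A')\Vdash\{\kappa_w:w\in\Gamma\cap\mathrm{MS}_{\dot G}\}\subseteq\dot C .$$

## 4. The sealing theorem

Throughout Sections 4 and 5 we assume:

$$u=u^j{\restriction}\rho,\qquad \operatorname{cf}(\rho)>\kappa^+,\qquad\text{no }\tau<\rho\text{ is a repeat point.}\tag{$*$}$$

Such sequences are constructed in Section 6. Fix a generic $G\subseteq\mathbb R_u$.

### Isolating one measure

For $0<\tau<\rho$ choose $A\in U_\tau$ that belongs to no earlier measure, and let
$$B_\tau=\{w\in A:\operatorname{lh}w>0\text{ and }A\cap V_{\kappa_w}\notin w(\xi)\text{ for all }\xi<\operatorname{lh}w\}.$$
Since $j(A)\cap V_\kappa=A$, we have $B_\tau\in U_\sigma$ exactly when $\sigma$ is the least index with $A\in U_\sigma$. That is, $B_\tau\in U_\sigma$ if and only if $\sigma=\tau$. By (R4), the set
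$$D_\tau=\{\kappa_w:w\in B_\tau\cap\mathrm{MS}_G\}$$
is unbounded in $\kappa$.

**Lemma 2.**

1. *If $E\in U_\tau$, then almost all $w\in B_\tau\cap\mathrm{MS}_G$ lie in $E$.*
2. *If $C\in V[G]$ is a club in $\kappa$, then $D_\tau\setminus C$ is bounded for all sufficiently large $\tau<\rho$.*

*Proof.* (1) The set $B_\tau\setminus E$ belongs to none of the measures of $u$. Apply (R4) to its complement.

(2) By (R5) and density, there is $\Gamma\in V$ that belongs to $U_\tau$ for all large $\tau$ and satisfies $\{\kappa_w:w\in\Gamma\cap\mathrm{MS}_G\}\subseteq C$. Apply (1) to $\Gamma$. ∎

### Local names and their limits

An *array* is a sequence $a=\langle a(\gamma,i):i<\gamma<\kappa\rangle$ with $a(\gamma,i)\in{}^\gamma2$. The next lemma is a form of a well-known representation lemma; compare [BZ, Section 2.2].

**Lemma 3.** *Let $\dot a$ be an $\mathbb R_u$-name for an array. In $V$ one can assign to each $w\in V_\kappa$ of positive length a set $A^{\dot a}_w\in F(u)$, and an $\mathbb R_w$-name $\dot a_w$ for a function $\kappa_w\to{}^{\kappa_w}2$, such that*
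$$1_w{}^\frown(u,A^{\dot a}_w)\Vdash\ \forall i<\kappa_w\ \ \dot a(\kappa_w,i)=\dot a_w(i).\tag{1}$$
*Moreover, for almost all $w\in\mathrm{MS}_G$ of positive length, $\dot a^G(\kappa_w,i)=\dot a_w^{G_w}(i)$ for all $i<\kappa_w$.*

*Proof.* Fix $w$. For each $r\in\mathbb R_w$ and $i,\alpha<\kappa_w$, use (R2) to find $r'\le r$ and $A_{r,i,\alpha}\in F(u)$ such that $r'{}^\frown(u,A_{r,i,\alpha})$ decides the bit $\dot a(\kappa_w,i)(\alpha)$. There are fewer than $\kappa$ such triples, so the intersection $A^{\dot a}_w$ of these sets lies in $F(u)$. For each $i,\alpha$, the set of $r'$ such that $r'{}^\frown(u,A^{\dot a}_w)$ decides that bit is dense in $\mathbb R_w$. These decisions define a name $\dot a_w$ satisfying (1).

Let $A$ be the diagonal intersection of the sets $A^{\dot a}_w$. By density, $G$ contains a condition $p=t^\frown(u,B)$ with $B\subseteq A$. Let $w\in\mathrm{MS}_G$ have positive length and lie above $t$. Choose $q\le p$ in $G$ in which $w$ appears.

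Consider any $v\neq u$ that appears in $q$ above $w$, or that belongs to a measure one set of $q$ above $w$. Then $v\in A$ and $w\in V_{\kappa_v}$, so $v\in A^{\dot a}_w$. Hence $q$ extends the condition in (1). ∎

Fix such an assignment for each $\dot a$. For $0<\tau<\rho$ define the *limit of $\dot a$ at $\tau$* by
$$\dot a^\tau=j(w\mapsto\dot a_w)(u{\restriction}\tau).$$
In $M$ this is an $\mathbb R_{u\restriction\tau}$-name for a function $\kappa\to{}^\kappa2$. Forcing statements about it are evaluated in $M$. The poset $\mathbb R_{u\restriction\tau}$ is the same in $M$ and in $V$, and it has the same stems as $\mathbb R_u$. In particular it is $\kappa^+$-c.c. in $V$.

The next lemma says that sufficiently late limits keep distinct objects distinct.

**Lemma 4.** *Let $\dot a,\dot b$ be names for arrays and let $i<\kappa$. Suppose $1_u$ forces that $\dot a(\gamma,i)\ne\dot b(\gamma,i)$ for all sufficiently large $\gamma<\kappa$. Then for all sufficiently large $\tau<\rho$,*
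$$1_{u\restriction\tau}\Vdash\dot a^\tau(i)\ne\dot b^\tau(i).$$

*Proof.* Let $\dot C$ name a final segment of $\kappa\setminus(i+1)$ on which the inequality holds. Fix a stem $t$. By (R5) there are $A_t\in F(u)$, an ordinal $0<\tau_t<\rho$, and a set $\Gamma_t\in\bigcap_{\tau_t\le\tau<\rho}U_\tau$ such that
$$t^\frown(u,A_t)\Vdash\{\kappa_w:w\in\Gamma_t\cap\mathrm{MS}_{\dot G}\}\subseteq\dot C .$$

Suppose that $w\in\Gamma_t\cap A_t$ has positive length, that $t,i\in V_{\kappa_w}$, and that $A_t\cap V_{\kappa_w}\in F(w)$. Let $r=t^\frown(w,A_t\cap V_{\kappa_w})$. The condition
$$r^\frown(u,A_t\cap A^{\dot a}_w\cap A^{\dot b}_w)$$
extends $t^\frown(u,A_t)$ and forces $w\in\mathrm{MS}_{\dot G}$. It also extends the conditions in (1) for both $\dot a$ and $\dot b$. Therefore it forces $\dot a_w(i)\ne\dot b_w(i)$. By (R3), $r$ forces this in $\mathbb R_w$.

Apply $j$ to the statement just proved. For $\tau_t\le\tau<\rho$, the sequence $u{\restriction}\tau$ satisfies the hypotheses on $w$. Indeed, it lies in $j(\Gamma_t\cap A_t)$, and $j(A_t)\cap V_\kappa=A_t\in F(u{\restriction}\tau)$. As $j$ fixes $t$ and $i$, we obtain
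$$t^\frown(u{\restriction}\tau,A_t)\Vdash\dot a^\tau(i)\ne\dot b^\tau(i).\tag{2}$$

There are only $\kappa$ stems, so $\sup_t\tau_t<\rho$. For $\tau$ above this supremum, (2) holds for every $t$. Every condition in $\mathbb R_{u\restriction\tau}$ is compatible with the condition in (2) that has the same stem. The conclusion follows. ∎

For the Borel conjecture at an inaccessible cardinal we need the next theorem only when $x_{\nu,i}$ does not depend on $i$. The extra index is used for Cohen reals.

**Theorem 5 (Sealing).** *In $V[G]$, let $x_{\nu,i}\in{}^\kappa2$ for $\nu<\kappa^+$ and $i<\kappa$, and suppose that $x_{\nu,i}\ne x_{\mu,i}$ whenever $\nu\ne\mu$. Then every sufficiently large $\tau<\rho$ has the following property.*

*Whenever $\langle\varphi(\gamma):\gamma\in D_\tau\rangle\in V[G]$ satisfies $\varphi(\gamma)\subseteq{}^\gamma2$ and $|\varphi(\gamma)|\le\gamma$, there are at most $\kappa$ many $\nu$ for which the set*
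$$\{\gamma\in D_\tau:\exists i<\gamma\ \ x_{\nu,i}{\restriction}\gamma\in\varphi(\gamma)\}\tag{3}$$
*is unbounded in $\kappa$.*

*Proof.* Choose names $\dot x_{\nu,i}$ for the given family. By mixing with a fixed ground model family, we may assume that $1_u$ forces the hypothesis. Let $\dot a_\nu$ name the array $(\gamma,i)\mapsto\dot x_{\nu,i}{\restriction}\gamma$.

Lemma 4 applies to each triple $(\nu,\mu,i)$ with $\nu\ne\mu$. There are $\kappa^+<\operatorname{cf}(\rho)$ such triples. So every sufficiently large $\tau<\rho$ satisfies
$$1_{u\restriction\tau}\Vdash\dot a^\tau_\nu(i)\ne\dot a^\tau_\mu(i)\qquad\text{for all }\nu\ne\mu\text{ and }i<\kappa.\tag{4}$$
Fix such a $\tau$.

Now let $\varphi$ be given. In $V[G]$ choose an array $s$ with $\varphi(\gamma)\subseteq\{s(\gamma,k):k<\gamma\}$ for all $\gamma\in D_\tau$. Let $\dot s$ be a name for $s$ that $1_u$ forces to be an array. In $V$, for $i,k<\kappa$, let
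$$I_{i,k}=\{\nu<\kappa^+:\text{some }r\in\mathbb R_{u\restriction\tau}\text{ forces }\dot a^\tau_\nu(i)=\dot s^\tau(k)\}.$$
By (4), conditions witnessing that two different ordinals belong to $I_{i,k}$ are incompatible. Hence $|I_{i,k}|\le\kappa$, and $I=\bigcup_{i,k<\kappa}I_{i,k}$ has size at most $\kappa$.

Let $\nu\notin I$. Then $1_{u\restriction\tau}$ forces that $\dot a^\tau_\nu(i)\ne\dot s^\tau(k)$ for all $i,k<\kappa$. By the definitions of the limits and of $U_\tau$,
$$E=\{w:\operatorname{lh}w>0\text{ and }1_w\Vdash\forall i,k<\kappa_w\ \ (\dot a_\nu)_w(i)\ne\dot s_w(k)\}\in U_\tau .$$
By Lemma 2(1), almost all $w\in B_\tau\cap\mathrm{MS}_G$ lie in $E$. By Lemma 3, for almost all of them the names $(\dot a_\nu)_w$ and $\dot s_w$ give the true values of the two arrays at $\kappa_w$. So for all sufficiently large $\gamma\in D_\tau$ and all $i,k<\gamma$, we have $x_{\nu,i}{\restriction}\gamma\ne s(\gamma,k)$. Thus the set (3) is bounded. ∎

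## 5. The Borel conjecture in the extension

**Lemma 6.** *Let $X\subseteq{}^\kappa2$ have strong measure zero and let $D\subseteq\kappa$ be unbounded. Then there are $s_\gamma\in{}^\gamma2$, for $\gamma\in D$, such that every $x\in X$ extends $s_\gamma$ for unboundedly many $\gamma\in D$.*

*Proof.* Split $D$ into $\kappa$ disjoint sets of size $\kappa$. Apply the definition of strong measure zero to the increasing enumeration of each piece. Every $x\in X$ then extends some $s_\gamma$ from each piece. ∎

**Theorem 7.** *Under $(*)$, in $V[G]$ the cardinal $\kappa$ is inaccessible and $\mathrm{BC}(\kappa)$ holds.*

*Proof.* Inaccessibility is part of (R1). Suppose that a strong measure zero set contains distinct points $x_\nu$ for $\nu<\kappa^+$. Apply Theorem 5 with $x_{\nu,i}=x_\nu$, and fix a sufficiently large $\tau$. Apply Lemma 6 to $D_\tau$, and put $\varphi(\gamma)=\{s_\gamma\}$. Then the set (3) is unbounded for every $\nu<\kappa^+$, a contradiction. ∎

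**Proposition 8.** *Under $(*)$, in $V[G]$ we have $\mathfrak b_\kappa=\mathfrak d_\kappa=\operatorname{cf}(\rho)$, $\operatorname{cov}(\mathcal M_\kappa)=\kappa^+$ and $\operatorname{non}(\mathcal M_\kappa)=2^\kappa$.*

*Proof.* The chain condition preserves $\operatorname{cf}(\rho)$. Let $d_\tau(\alpha)=\min(D_\tau\setminus(\alpha+1))$. Given $f:\kappa\to\kappa$, apply Lemma 2(2) to the club of closure points of $f$. It follows that $d_\tau$ eventually dominates $f$ for all sufficiently large $\tau$. So every family of size less than $\operatorname{cf}(\rho)$ is bounded, and the $d_\tau$ for $\tau$ in a cofinal subset of $\rho$ form a dominating family.

For the meagre ideal we use $D_1$. Give $Y=\prod_{\gamma\in D_1}{}^\gamma2$ the topology in which basic open sets fix boundedly many coordinates. Concatenation is a homeomorphism from $Y$ onto ${}^\kappa2$. For $x\in{}^\kappa2\cap V$, the set
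$$H_x=\{y\in Y:y(\gamma)=x{\restriction}\gamma\text{ for unboundedly many }\gamma\in D_1\}$$
is an intersection of $\kappa$ dense open sets.

We claim that each $y\in Y$ belongs to at most $\kappa$ of the sets $H_x$. Let $\dot s$ name an array with $s(\gamma,0)=y(\gamma)$ for $\gamma\in D_1$. By the chain condition, there are at most $\kappa$ many $x\in{}^\kappa2\cap V$ such that some condition in $\mathbb R_{u\restriction1}$ forces $\dot s^1(0)=\check x$. For any other $x$, since $j(x){\restriction}\kappa=x$, we have
$$\{w:\operatorname{lh}w>0\text{ and }1_w\Vdash\dot s_w(0)\ne\check x{\restriction}\kappa_w\}\in U_1 .$$
Lemmas 2(1) and 3 then give $y\notin H_x$. This proves the claim.

It follows that any $\kappa^+$ of the meagre sets $Y\setminus H_x$ cover $Y$. Since $|{}^\kappa2\cap V|=2^\kappa$, it also follows that every subset of $Y$ of size less than $2^\kappa$ is disjoint from some $H_x$, and so is meagre. The reverse inequalities hold because ${}^\kappa2$ is not meagre. ∎

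The next proof replaces a name by the record of which conditions force its bits, as in the termspace tree of [HM, Section 2].

**Proposition 9.** *Under $(*)$, $\mathrm{BC}(\kappa)$ holds after adding $\kappa$ Cohen reals to $V[G]$.*

*Proof.* Work in $V[G]$. For $\gamma\le\kappa$ let $\mathbb P_\gamma$ be the poset of finite partial functions from $\gamma$ to $2$. Enumerate $\mathbb P_\kappa$ as $\langle p_i:i<\kappa\rangle$. Let $\dot x_\nu$, for $\nu<\kappa^+$, be $\mathbb P_\kappa$-names forced to be distinct elements of ${}^\kappa2$. By mixing, it suffices to show that every such family is forced not to have strong measure zero.

By the countable chain condition, for each $\nu$ there is a club $C_\nu$ of $\gamma<\kappa$ such that $\mathbb P_\gamma=\{p_i:i<\gamma\}$ and $\dot x_\nu{\restriction}\gamma$ is equivalent to a $\mathbb P_\gamma$-name. Using Gödel pairing, define $x_{\nu,i}\in{}^\kappa2$ by
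$$x_{\nu,i}(\langle k,\alpha\rangle)=1\iff p_k\le p_i\text{ and }p_k\Vdash\dot x_\nu(\alpha)=1 .$$
If $\nu\ne\mu$, some extension of $p_i$ forces opposite values for some bit of $\dot x_\nu$ and $\dot x_\mu$. Hence $x_{\nu,i}\ne x_{\mu,i}$. Choose $\tau$ large enough for Theorem 5. By Lemma 2(2) and $\operatorname{cf}(\rho)>\kappa^+$, we may also arrange that $D_\tau\setminus C_\nu$ is bounded for every $\nu$.

Let $\dot s_\gamma$, for $\gamma\in D_\tau$, be any $\mathbb P_\kappa$-names for elements of ${}^\gamma2$. Let $O_\gamma$ be the open set of conditions that force $\dot s_\gamma=\sigma$ for some $\mathbb P_\gamma$-name $\sigma$. Choose a maximal antichain in $O_\gamma$, and one such $\sigma$ for each of its members. This gives a countable set $\Sigma_\gamma$ of names.

Each $\gamma\in D_\tau$ is a cardinal, so pairing maps $\gamma\times\gamma$ onto $\gamma$. For $\sigma\in\Sigma_\gamma$ and $i<\gamma$ define $y_{\sigma,i}\in{}^\gamma2$ by
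$$y_{\sigma,i}(\langle k,\alpha\rangle)=1\iff p_k\le p_i\text{ and }p_k\Vdash\sigma(\alpha)=1 .$$
Let $\varphi(\gamma)$ be the set of all these $y_{\sigma,i}$. It has size at most $\gamma$.

Suppose $\gamma\in D_\tau\cap C_\nu$ and some $q$ forces $\dot s_\gamma=\dot x_\nu{\restriction}\gamma$. Then $q\in O_\gamma$, so some $r\le q$ forces $\sigma=\dot x_\nu{\restriction}\gamma$ for some $\sigma\in\Sigma_\gamma$. Both sides are equivalent to $\mathbb P_\gamma$-names, so $r{\restriction}\gamma$ already forces this. Write $r{\restriction}\gamma=p_i$ with $i<\gamma$. Then
$$x_{\nu,i}{\restriction}\gamma=y_{\sigma,i}\in\varphi(\gamma).$$

By Theorem 5 there is a $\nu$ for which this happens only boundedly often. For that $\nu$ and all sufficiently large $\gamma\in D_\tau$, it is forced that $\dot s_\gamma\ne\dot x_\nu{\restriction}\gamma$. The names $\dot s_\gamma$ were arbitrary. By Lemma 6, applied in the Cohen extension, the family does not have strong measure zero. ∎

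## 6. Proof of Theorem A

It remains to find sequences satisfying $(*)$ and to preserve large cardinals. Let $j:V\to M$ be as in Section 3. The first lemma is well known; see [BZ, Section 2.2].

**Lemma 10.** *No $\tau<2^\kappa$ is a repeat point of $u^j$.*

*Proof.* For each cardinal $\gamma<\kappa$ fix an injection $e(\gamma)$ from the cardinal $2^\gamma$ into $\mathcal P(\gamma)$. We have $(2^\kappa)^M=2^\kappa$, so we may put $z=j(e)(\kappa)(\tau)$. Let
$$A=\{w:\operatorname{lh}w<2^{\kappa_w}\text{ and }e(\kappa_w)(\operatorname{lh}w)=z\cap\kappa_w\}.$$
For $\sigma\le\tau$, we have $A\in U_\sigma$ if and only if $j(e)(\kappa)(\sigma)=z$. This holds if and only if $\sigma=\tau$. ∎

Distinct ordinals that are not repeat points are witnessed by distinct subsets of $V_\kappa$. So $u^j$ has a repeat point below $(2^\kappa)^+$.

**Lemma 11.** *Suppose $2^\kappa=2^{\kappa^+}$, and let $\rho$ be the least repeat point of $u^j$. Then $\operatorname{cf}(\rho)>\kappa^+$.*

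*Proof.* For each cardinal $\gamma<\kappa$ fix a map
$$e(\gamma):\mathcal P(\gamma)\to[\mathcal P(V_\gamma)]^{\le\gamma^+}$$
that is surjective whenever a surjection exists. At $\kappa$ such a surjection exists in $V$. It lies in $M$ because $H((2^\kappa)^+)\subseteq M$. So $j(e)(\kappa)$ maps $\mathcal P(\kappa)$ onto $[\mathcal P(V_\kappa)]^{\le\kappa^+}$ as computed in $V$.

Suppose the lemma fails. Then there is $I\subseteq\rho$ of size at most $\kappa^+$ that is contained in no $\sigma<\rho$. This includes the case that $\rho$ is a successor. For $\tau\in I$ choose $A_\tau\in U_\tau$ that belongs to no earlier measure. Choose $z\subseteq\kappa$ with $j(e)(\kappa)(z)=\{A_\tau:\tau\in I\}$, and let
$$A=\{w:\text{every member of }e(\kappa_w)(z\cap\kappa_w)\text{ belongs to some measure of }w\}.$$
Then $A\in U_\sigma$ if and only if every $A_\tau$ with $\tau\in I$ belongs to some $U_\xi$ with $\xi<\sigma$. This holds if and only if $I\subseteq\sigma$. So $A$ belongs to $U_\rho$ and to no earlier measure, contradicting the choice of $\rho$. ∎

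That repeat points preserve large cardinals goes back to Radin and Mitchell; see [R] and [G, Section 5]. We include a proof of the version we need.

**Lemma 12.** *Let $\rho<(2^\kappa)^+$ be a repeat point of $u^j$, and let $u=u^j{\restriction}\rho$. Suppose $\kappa\le\theta<j(\kappa)$ and ${}^\theta M\subseteq M$. Then $\kappa$ is $\theta$-supercompact in every extension $V[G]$ by $\mathbb R_u$.*

*Proof.* Since $\rho$ is a repeat point, $F(u)\subseteq U_\rho$. That is, $u\in j(A)$ for every $A\in F(u)$. For $p=t^\frown(u,A)\in\mathbb R_u$ and $B\in j(F(u))$, write
$$p*B=p^\frown(j(u),B)\in j(\mathbb R_u).$$
If $B\subseteq j(A)$, then $p*B\le j(p)$.

Call a sentence $\psi$ of the forcing language of $j(\mathbb R_u)$ over $M$ *accepted* if $p*B\Vdash\psi$ for some $p\in G$ and some $B$. These conditions form a directed set. So the accepted sentences are consistent and closed under finite conjunctions and forced consequences. They include $j(\psi)$ for every $\psi$ forced by a member of $G$. By the Prikry property in $M$ and the genericity of $G$, every sentence or its negation is accepted.

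We claim that if $\langle\psi_\alpha:\alpha<\theta\rangle\in V$ and every $\psi_\alpha$ is accepted, then their conjunction is accepted. Here the $\psi_\alpha$ are instances of a single formula with varying names. The sequence lies in $M$, so the conjunction is expressible there.

For each $\alpha$ choose a maximal antichain of conditions $q\in\mathbb R_u$, together with sets $B_{\alpha,q}$, such that $q*B_{\alpha,q}$ decides $\psi_\alpha$. There are at most $\theta$ such sets. By the closure of $M$, their intersection $B$ lies in $j(F(u))$.

Suppose that $p*B'$ forces the conjunction to fail, where $p\in G$ and $B'\subseteq B$. Given $q\le p$, some extension $q'{}^\frown r$ of $q*B'$, with $q'\in\mathbb R_u$, forces a particular $\psi_\alpha$ to fail. Extend $q'$ to a condition $q''$ below a member of the $\alpha$-th antichain. Then $q''*B$ decides $\psi_\alpha$ and is compatible with $q'{}^\frown r$, so it forces $\neg\psi_\alpha$. Such conditions $q''$ are therefore dense below $p$. Hence some $\neg\psi_\alpha$ is accepted, a contradiction. This proves the claim.

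In $V[G]$ define
$$W=\{\dot X^G\subseteq\mathcal P_\kappa(\theta):\text{ the sentence }j[\theta]\in j(\dot X)\text{ is accepted}\}.$$
The properties of acceptance listed above show that $W$ is a well-defined fine ultrafilter. Apply the claim to sentences of the form $j[\theta]\in j(\dot X_\alpha)$. It shows that $W$ is closed under intersections of fewer than $\kappa$ sets and under diagonal intersections. So $W$ witnesses that $\kappa$ is $\theta$-supercompact. ∎

**Proof of Theorem A.**

(1) By Lemma 10, the sequence $u=u^j{\restriction}\lambda$ satisfies $(*)$. Apply (R1), Theorem 7 and Proposition 8.

(2) Let $\rho$ be the least repeat point of $u^j$. By Lemma 11, $u=u^j{\restriction}\rho$ satisfies $(*)$, so $\mathbb R_u$ forces $\mathrm{BC}(\kappa)$ by Theorem 7. By Lemma 12 with $\theta=\kappa$, the cardinal $\kappa$ remains measurable.

Now suppose $\kappa$ is supercompact. For each $\theta\ge2^\kappa$, a $\theta$-supercompactness embedding satisfies the assumptions of Section 3. Its derived sequence, cut at its least repeat point, belongs to the set $H((2^\kappa)^+)$. So a single sequence $u$ arises in this way for arbitrarily large $\theta$. This $u$ satisfies $(*)$ by Lemma 11. By Theorem 7 and Lemma 12, $\mathbb R_u$ forces that $\mathrm{BC}(\kappa)$ holds and that $\kappa$ is supercompact.

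(3) This is Proposition 9. After adding $\kappa$ Cohen reals to a model in which $\kappa$ is inaccessible, we have $\kappa^{<\kappa}=\kappa=2^{\aleph_0}$. ∎

Two questions remain. Theorems A and B do not determine the exact consistency strength of $\mathrm{BC}(\kappa)$ at a weakly compact cardinal. They also do not decide whether $\mathrm{BC}(\kappa)$ can hold at the least inaccessible cardinal.

## References

[BBFM] J. Brendle, A. Brooke-Taylor, S.-D. Friedman, D. C. Montoya, *Cichoń's diagram for uncountable cardinals*, Israel J. Math. 225 (2018). arXiv:1611.08140.

[BN] O. Ben-Neria, *Diamonds, compactness, and measure sequences*, J. Math. Log. 19 (2019). arXiv:1705.01611.

[BZ] O. Ben-Neria, J. Zhang, *Compactness and guessing principles in the Radin extensions*, J. Math. Log. 23 (2023). arXiv:2105.01037.

[CS] N. S. Chapman, J. P. Schürz, *Strong measure zero sets on $2^\kappa$ for $\kappa$ inaccessible*. arXiv:1908.10718.

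[G] M. Gitik, *Prikry-type forcings*, in: Handbook of Set Theory, Springer, 2010.

[H] A. Halko, *Negligible subsets of the generalized Baire space $\omega_1^{\omega_1}$*, Ann. Acad. Sci. Fenn. Math. Diss. 107 (1996).

[HM] Y. Hayut, S. Müller, *Perfect subtree property for weakly compact cardinals*, Israel J. Math. 253 (2023).

[HS] A. Halko, S. Shelah, *On strong measure zero subsets of ${}^\kappa2$*, Fund. Math. 170 (2001), 219–229.

[JS] R. Jensen, J. Steel, *$K$ without the measurable*, J. Symb. Log. 78 (2013).

[KKLW] Y. Khomskii, M. Koelbing, G. Laguzzi, W. Wohofsky, *Laver trees in the generalized Baire space*, Israel J. Math. 255 (2023). arXiv:2009.01886.

[KLLS] Y. Khomskii, G. Laguzzi, B. Löwe, I. Sharankou, *Questions on generalised Baire spaces*, Math. Log. Q. 62 (2016), 439–456.

[L1] R. Laver, *On the consistency of Borel's conjecture*, Acta Math. 137 (1976).

[L2] R. Laver, *Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing*, Israel J. Math. 29 (1978).

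[MS] W. J. Mitchell, E. Schimmerling, *Covering at limit cardinals of $K$*, J. Math. Log. 24 (2024).

[R] L. B. Radin, *Adding closed cofinal sequences to large cardinals*, Ann. Math. Logic 22 (1982).

[SS] E. Schimmerling, J. R. Steel, *The maximality of the core model*, Trans. Amer. Math. Soc. 351 (1999).

[St] J. R. Steel, *An outline of inner model theory*, in: Handbook of Set Theory, Springer, 2010.
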